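# The limit shape of a uniformly random concave function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take $N$ independent points with law $\mu$ in a convex body in $\mathbb R^d$, and choose the values of a concave function at these points according to Lebesgue measure. We prove that, in every dimension and for almost every choice of the points, the entropy of this model near a function $\psi$ is $\frac1d\int\log\det(-D^2\psi)\,d\mu$ plus a constant. For a general class of convex energies, the resulting log-concave Gibbs measures satisfy a large deviation principle and have a limit shape, which is unique up to affine functions. On the unit simplex, a bound on the Jensen gap produces the Shannon entropy. If the slopes are confined to a convex body, the limit is a Brenier potential, and the induced random measure has the Boltzmann entropy as its rate function. We also identify the limit of the posterior under the flat prior in concave regression, and show that this posterior is inconsistent.

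## 1. Introduction

### 1.1. Motivations

Baxendale and Wong [7] set out to construct tractable probability measures on multivariate concave functions. They took minimums of i.i.d. hyperplanes, and obtained a Poisson limit for the hard minimum and a deterministic limit for a fixed soft minimum. In their model the shape comes from the law of the hyperplanes. This paper asks what a concave function looks like when it is chosen *uniformly*. The answer bears on each of the three applications behind [7].

#### 1.1.1. Nonparametric Bayesian statistics

On an interval, a gamma or Dirichlet process for the second derivative gives a natural prior on concave functions. As noted in [7], this has no evident extension to several variables, where the second derivative is a matrix. Priors built from hyperplanes, such as that of [16], are used instead.

We observe that, in one dimension, putting exponential weights on finitely many knots amounts to putting an exponentially tilted Lebesgue measure on the values at the knots (Section 2.3). The second description makes sense in every dimension and gives a log-concave measure. What is lost is independence, since the Hessians at different places must be compatible. We show that the large deviations can nevertheless be computed. They are those of a field of Wishart matrices, restricted to fields that are Hessians.

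#### 1.1.2. Stochastic portfolio theory

Concave functions on the simplex measure market diversity and generate portfolios. The basic example is the Shannon entropy $H(p)=-\sum p_i\log p_i$ [15]. We show that $H$ is also the *typical* concave function with a given Jensen gap. Dually, a hard minimum of hyperplanes that are all active converges to the soft minimum, which in [7] is part of the definition of the model.

#### 1.1.3. Optimal transport

The gradient of a random concave function pushes a reference measure forward to a random measure. The entropic measure of von Renesse and Sturm [26, 27] is meant to realize the formal density $e^{-\beta\,\mathrm{Ent}}$ on Wasserstein space, and is built from the Dirichlet process. We show that plain Lebesgue measure on concave potentials has this form at the level of large deviations, with $\beta=N/d$.

**Remark 1.1 (Earlier work).** Random points in convex position are well understood in the plane [3, 5, 6]. In higher dimensions Bárány [4] found the order of the probability of convex position; see [19] for a variant with a flat floor. These works also average over the horizontal coordinates, which we hold fixed.

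The closest results for surfaces concern hives, which are concave functions on a two-dimensional lattice [22]. Narayanan and Sheffield [23] proved a large deviation principle for hives with an implicitly defined surface tension. Narayanan and Vu [24] recently proved that this surface tension is strictly convex. Their limit shape theorem for general boundary data is conditional on the absence of singular curvature. For our model the surface tension is identified in every dimension, and singular curvature is ruled out.

Cutting and gluing is the usual route to such variational principles [12, 23]. Bronshtein's bound was used for hives in [22], and coverings at points of second differentiability are familiar from the theory of affine surface area [18]. For linear energies our variational problem is Donaldson's toric Mabuchi functional [13], whose critical points solve Abreu's equation [1]. Berman [8] obtains Monge–Ampère equations from a different kind of statistical mechanics, that of interacting point processes.

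### 1.2. Summary of the paper

Let $X_1,X_2,\ldots$ be i.i.d. with law $\mu$ on a convex body in $\mathbb R^d$. Our central result, Theorem 3.1, says that almost surely
$$
\operatorname{vol}\{(\varphi(X_1),\ldots,\varphi(X_N)):\varphi\text{ concave},\ \varphi\approx\psi\}
\approx N^{-2N/d}\exp\Big(Ns_0+\frac Nd\int\log\det(-D^2\psi)\,d\mu\Big),
$$
where $s_0$ does not depend on $\psi$. The determinant appears because the design is locally invariant in law under volume-preserving linear maps.

Section 2 defines the model, and Section 3 proves this formula. In Section 4 we add a convex energy, prove a large deviation principle (Theorem 4.1), and show that the limit shape is unique up to affine functions (Theorem 4.2). Section 5 treats the three applications. The constant $s_0$ involves a number $\kappa_d$, which we compute only for $d=1$. It does not affect any rate function or limit shape. We do not study fluctuations around the limit.

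## 2. Concave functions on a random design

### 2.1. Preliminaries

Let $K\subset\mathbb R^d$, $d\ge1$, be a convex body whose interior $K^\circ$ contains $0$. Let $\mu$ be a probability measure with a density $\rho$ that is positive and Lipschitz on $K$. The *design* $X_1,X_2,\ldots$ is i.i.d. with law $\mu$. We write $q(x)=-|x|^2/2$, and $C$ denotes constants that may change from line to line.

Let $\mathcal C$ be the set of concave functions $K^\circ\to\mathbb R$, with a metric $\operatorname{dist}$ for local uniform convergence. Put $\mathcal C_M=\{\psi\in\mathcal C:\|\psi\|_1\le M\}$, where $\|\psi\|_1=\int_K|\psi|\,dx$. Let $\mathcal C^\infty$ consist of the functions that are smooth, with negative definite Hessian, in a neighborhood of $K$. We write
$$
B(\psi,r)=\{\varphi\in\mathcal C:\ \sup|\varphi-\psi|+\operatorname{Lip}(\varphi-\psi)\le r\}.
$$

For $\psi\in\mathcal C$ the distribution $-D^2\psi$ is a positive semidefinite matrix measure. Let $A_\psi$ be the density of its absolutely continuous part. By Aleksandrov's theorem [14], at almost every $x$ the function $\psi$ has a second order Taylor expansion with Hessian $-A_\psi(x)$. For integrable $\psi\in\mathcal C$ define the *entropy*
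$$
S(\psi)=\frac1d\int\log\det A_\psi\,d\mu .
$$
The following facts are proved in the appendix.

**Lemma 2.1.**

(i) *Let $K_j=(1-2^{-j})K$, $j\ge1$. If $\psi\in\mathcal C_M$, then $|\psi|$ and the Lipschitz constant of $\psi$ are at most $CM2^{(d+1)j}$ on $K_j$. The set $\mathcal C_M$ is compact.*

(ii) *$S$ is well defined and concave, with values in $[-\infty,\infty)$. Moreover $S(t\psi)=S(\psi)+\log t$ for $t>0$, and $S(\psi)\le C+\log\|\psi\|_1$.*

(iii) *Let $S(\psi)>-\infty$. Put $\psi_t(x)=\psi(tx)$ and $\psi_{t,h}=\psi_t*k_h+hq$, where $k_h$ is a standard mollifier. Then $S(\psi_t)\to S(\psi)$ as $t\uparrow1$. For fixed $t<1$ and $h\downarrow0$, the functions $\psi_{t,h}$ lie in $\mathcal C^\infty$, converge to $\psi_t$ uniformly on $K$, and satisfy $\liminf S(\psi_{t,h})\ge S(\psi_t)$.*

(iv) *Almost surely, for every $M$, the supremum of $\operatorname{dist}(\varphi,\varphi')$ over $\varphi\in\mathcal C_M$ and $\varphi'\in\mathcal C$ that agree at $X_1,\ldots,X_N$ tends to $0$ as $N\to\infty$.*

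Bronshtein's theorem [10] states that the concave functions on a convex body $D$ that are bounded by $b$ and $b$-Lipschitz can be covered by $\exp(C_D(b/\epsilon)^{d/2})$ uniform balls of radius $\epsilon$, for $0<\epsilon\le b$. Take $\epsilon=bk^{-2/d}$. It follows that the values of these functions at *any* $k$ points of $D$ fill a set of volume at most
$$
(C_D'\,b\,k^{-2/d})^k. \tag{2.1}
$$

### 2.2. The probabilistic model

Given an *energy* $G:\mathcal C\to(-\infty,\infty]$, define for $y\in\mathbb R^N$
$$
G_N(y)=\inf\{G(\psi):\psi\in\mathcal C,\ \psi(X_i)=y_i\text{ for }i\le N\},
$$
with $\inf\emptyset=\infty$. Our model is the probability measure
$$
\Pi_N(dy)=\frac1{Z_N}e^{-NG_N(y)}\,dy,\qquad Z_N=\int_{\mathbb R^N}e^{-NG_N(y)}\,dy .
$$
Let $Y\sim\Pi_N$. Take the least concave majorant of the points $(X_i,Y_i)$ on the convex hull of the design, and extend it to $K$ as the minimum of its affine pieces. This random minimum of hyperplanes is denoted by $\Psi_N$. It satisfies $\Psi_N(X_i)=Y_i$, and this is the only property we use.

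**Assumption 2.2.** There is a closed convex set $\Gamma\subset\mathbb R^d$ with $0$ in its interior (possibly $\Gamma=\mathbb R^d$) such that $G(\psi)=G_0(\psi)$ if $\nabla\psi\in\Gamma$ a.e., and $G(\psi)=\infty$ otherwise. Moreover:

(a) $G_0:\mathcal C\to(-\infty,\infty]$ is convex and lower semicontinuous.

(b) $G(\psi)\ge a_0\|\psi\|_1-b_0$ for some $a_0,b_0>0$.

(c) There are $c\in\mathbb R$, $r_0>0$ and $C_0$ such that, for $\varphi,\psi\in\mathcal C$ and $0<\epsilon\le1$,
$$
\sup|\varphi-(1-\epsilon)\psi-\epsilon c|\le r_0\epsilon\quad\Longrightarrow\quad G_0(\varphi)\le(1-\epsilon)G_0(\psi)+C_0\epsilon ,
$$
where $0\cdot\infty=0$.

(d) $\limsup_{t\uparrow1}G_0(\psi_t)\le G_0(\psi)$ whenever $G(\psi)<\infty$.

Under this assumption $G$ is lower semicontinuous and $G_N$ is convex. By (b) and Lemma 2.1(i), $Z_N<\infty$. Theorem 4.1 shows that $Z_N>0$ for large $N$. Thus $\Pi_N$ is log-concave, and general samplers [17] apply whenever $G_N$ can be evaluated. If $G$ takes only the values $0$ and $\infty$, then $\Pi_N$ is the uniform distribution on a convex body of concave data.

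### 2.3. The one-dimensional case

Let $\mu$ be uniform on $K=[0,1]$; the choice of origin is immaterial. Let $G(\psi)=2\int\psi$ for $\psi\ge0$, and $G(\psi)=\infty$ otherwise. The smallest nonnegative concave interpolant of the data is $\sum_iw_i\,g(\cdot,X_i)$, where $g(x,x')=\min(x,x')-xx'$ and $w_i\ge0$. Hence
$$
G_N=\sum_i w_iX_i(1-X_i).
$$
The map $w\mapsto y$ is linear, so under $\Pi_N$ the atoms $w_i$ of the negative second derivative are independent exponential variables.

The Jacobian $\det(g(X_i,X_j))$ is the product of the $N+1$ spacings of the design. Writing $\gamma$ for Euler's constant, we obtain
$$
\frac1N\log(N^{2N}Z_N)\to-\gamma-\int_0^1\log(x(1-x))\,dx=2-\gamma \tag{2.2}
$$
in probability. For $d\ge2$ we know of no such coordinates.

## 3. The entropy of a concave function

### 3.1. Main result

For $F\subset\mathcal C$ and $I\subset\{1,\ldots,N\}$ put
$$
V_N(F;I)=N^{2|I|/d}\operatorname{vol}\{(\psi(X_i))_{i\in I}:\psi\in F\},
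$$
using outer measure if necessary. Write $V_N(F)$ when $I=\{1,\ldots,N\}$. For disjoint $I$ and $I'$,
$$
V_N(F;I\cup I')\le V_N(F;I)\,V_N(F;I'). \tag{3.1}
$$

**Theorem 3.1.** *There is a real number $\kappa_d$, depending only on $d$, such that the following holds for almost every design, with $s_0=\kappa_d-\frac2d\int\log\rho\,d\mu$.*

(i) *For every $M$ and every closed $F\subset\mathcal C_M$,*
$$\limsup_{N\to\infty}\frac1N\log V_N(F)\le s_0+\sup_FS .$$

(ii) *For every $\psi\in\mathcal C^\infty$ and $r>0$,*
$$\liminf_{N\to\infty}\frac1N\log V_N(B(\psi,r))\ge s_0+S(\psi).$$

*Moreover, $S$ is upper semicontinuous on each $\mathcal C_M$.*

We first show that a small fraction of the design points contributes little, in either direction. We then define $\kappa_d$ by a local problem near the paraboloid $q$, and compare the global problem with affine copies of the local one.

### 3.2. Small sets of design points

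Let $r_i=\min\{N^{-1/d},\ \min_{j\le N,\,j\ne i}|X_i-X_j|\}$.

**Lemma 3.2.** *Almost surely, for all large $N$, all $I\subset\{1,\ldots,N\}$ and all $M\ge1$,*
$$
\log V_N(\mathcal C_M;I)\le C(1+\log M)\sqrt{N|I|},\qquad
\sum_{i\in I}\log(N^{2/d}r_i^2)\ge-C\sqrt{N|I|}.
$$

*Proof.* Let $j(x)$ be the least $j$ with $x\in K_j$. Put $k=|I|$, and let $k_j$ be the number of $i\in I$ with $j(X_i)=j$. Apply (2.1) to the functions $\psi((1-2^{-j})\,\cdot)$ on $K$. With Lemma 2.1(i) and (3.1), this gives
$$
\log V_N(\mathcal C_M;I)\le\sum_jk_j\Big(\log(CM)+Cj+\frac2d\log\frac N{k_j}\Big).
$$
Since $\log x\le x$, we have $k_j\log(N/k_j)\le k_j\log(2^jN/k)+2^{-j}k$. Also $k\log(N/k)\le\sqrt{Nk}$. Finally $\mathbb E\,j(X_1)^2<\infty$, so Cauchy–Schwarz and the strong law give $\sum_jjk_j\le C\sqrt{Nk}$. The first bound follows.

For the second, put $\omega(z)=\mathbf 1_{\{|z|<1\}}\log^2|z|$. If $2^l\le N\le2^{l+1}$, then
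$$
\sum_{i\le N}\log^2(N^{1/d}r_i)\le\sum_{i\ne j\le2^{l+1}}\omega\big(2^{l/d}(X_i-X_j)\big).
$$
Since $\rho$ is bounded and $\omega,\omega^2$ are integrable, the right side has mean and variance $O(2^l)$. By Chebyshev's inequality and Borel–Cantelli it is eventually at most $C2^l$. Now apply Cauchy–Schwarz. ∎

**Lemma 3.3.** *Let $0\le\tau_i\le r_i^2/2$ for $i\le N$. There is a function $\chi_\tau$ on $\mathbb R^d$ such that $q+\chi_\tau$ is concave, $\chi_\tau(X_i)=-\tau_i$ for all $i$, $|\chi_\tau|\le N^{-2/d}$ and $\operatorname{Lip}\chi_\tau\le N^{-1/d}$.*

*Proof.* Take $\chi_\tau(x)=\min\{0,\ \min_i(|x-X_i|^2/2-\tau_i)\}$. Then $q+\chi_\tau$ is the minimum of $q$ and finitely many affine functions. The $i$th term is negative only where $|x-X_i|<r_i$, and the other claims follow. ∎

### 3.3. The constant $\kappa_d$

Let $Q=[-\frac12,\frac12]^d$. For $0<\delta\le1$ let $\mathcal F_\delta$ be the set of concave functions $v$ on the interior of $2Q$ with $|v-q|\le\delta$. These functions are uniformly Lipschitz on $\frac32Q$. For $x\in Q^m$ and $J\subset\{1,\ldots,m\}$ put
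$$
v_{m,\delta}(x;J)=m^{2|J|/d}\operatorname{vol}\{(v(x_i))_{i\in J}:v\in\mathcal F_\delta\},
$$
and let $f_{m,\delta}(x)=\frac1m\log v_{m,\delta}(x;\{1,\ldots,m\})$. The sets whose volume is taken are compact, convex and continuous in $x$, so $v_{m,\delta}$ is continuous in $x$.

Let $\xi_1,\xi_2,\ldots$ be i.i.d. uniform on $Q$, and write $\xi=(\xi_1,\ldots,\xi_m)$. Define
$$
\kappa(\delta)=\inf\{a:\ \mathbb P(f_{m,\delta}(\xi)>a)\le m^{-2}\text{ for all large }m\},\qquad\kappa_d=\lim_{\delta\downarrow0}\kappa(\delta).
$$
The function $\kappa(\delta)$ is nondecreasing. It is bounded above by (2.1). It is bounded below uniformly in $\delta$ by Lemmas 3.2 and 3.3 with $K=Q$. So $\kappa_d$ is finite. By Borel–Cantelli,
$$
\limsup_{m\to\infty}f_{m,\delta}(\xi)\le\kappa(\delta)\quad\text{a.s.} \tag{3.2}
$$
The definition guarantees only that values near $\kappa(\delta)$ occur with polynomially small probability. The next lemma shows that they become typical once a few points are discarded.

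**Lemma 3.4.** *Let $\delta,\eta\in(0,1)$. There are arbitrarily large $m$ for which, with probability at least $1-\eta$, some set $J$ satisfies*
$$
|J|\ge(1-\eta)m,\qquad\log v_{m,\delta}(\xi;J)\ge m(\kappa_d-C\sqrt\eta). \tag{3.3}
$$
*Here $C$ depends only on $d$.*

*Proof.* Since $\kappa_d-\eta<\kappa(\delta)$, the set $E=\{f_{m,\delta}>\kappa_d-\eta\}$ has probability greater than $m^{-2}$ for infinitely many $m$. Let $D$ be the Hamming distance from $\xi$ to $E$. The bounded differences inequality [21] gives
$$
m^{-2}<\mathbb P(D=0)\le\exp(-2(\mathbb ED)^2/m).
$$
Hence $\mathbb ED\le\sqrt{m\log m}$, and $\mathbb P(D>\eta m)\le\eta$ if $m$ is large.

Suppose $D\le\eta m$. Then $\xi$ agrees with some $x\in E$ on a set $J$ whose complement has $k\le\eta m$ elements. By (2.1),
$$
v_{m,\delta}(x;J^c)\le\big(C(m/k)^{2/d}\big)^k\le e^{C\sqrt\eta\,m}.
$$
The product bound (3.1) holds for $v_{m,\delta}$ as well, and gives (3.3). ∎

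### 3.4. The upper bound

For integrable $\psi\in\mathcal C$ let
$$
e_\psi=\kappa_d+\tfrac1d\log\det A_\psi-\tfrac2d\log\rho ,
$$
so that $\int e_\psi\,d\mu=s_0+S(\psi)$.

**Proposition 3.5.** *Let $\psi\in\mathcal C_M$ and $a>s_0+S(\psi)$. There is a nonrandom open neighborhood $U$ of $\psi$ such that $\limsup\frac1N\log V_N(U\cap\mathcal C_M)\le a$ almost surely.*

*Proof.* Adding $\epsilon q$ to every function translates the data and preserves volume. Also $S(\psi+\epsilon q)\downarrow S(\psi)$ as $\epsilon\downarrow0$. After enlarging $M$, we may therefore assume that $A:=A_\psi\ge\epsilon\,\mathrm{Id}$ a.e. In particular $e_\psi$ is integrable.

Fix a small $\eta>0$, and choose $\delta$ with $\kappa(\delta)\le\kappa_d+\eta$. Given $x$ and $s>0$, let $Tz=x+sA(x)^{-1/2}z$ and $P=T(Q)$, and define
$$
R\varphi(z)=s^{-2}\big[\varphi(Tz)-\psi(x)-\langle\nabla\psi(x),Tz-x\rangle\big].
$$
By the theorems of Aleksandrov and Lebesgue, the following hold for almost every $x$ and all small $s$:

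- $T(2Q)\subset K^\circ$, and $|R\psi-q|\le\delta/2$ on $2Q$;
- $e_\psi(x)$ is at most $\eta$ plus the $\mu$-average of $e_\psi$ over $P$;
- $\min_P\rho\ge(1-\eta)\max_P\rho$.

On a set of $\mu$-measure greater than $1-\eta$ the matrix $A$ is bounded, so these parallelepipeds have bounded eccentricity. Vitali's covering theorem gives finitely many disjoint ones, $P_1,\ldots,P_k$, of total $\mu$-measure at least $1-\eta$. Denote their data by $x_l,s_l,T_l,R_l$. Let $U$ be the set of $\varphi\in\mathcal C$ with $|\varphi-\psi|<\delta s_l^2/2$ on $T_l(2Q)$ for every $l$. Then $R_l\varphi\in\mathcal F_\delta$ for $\varphi\in U$.

Put $\rho_l=\min_{P_l}\rho$. Retain each design point $X_i\in P_l$ independently with probability $\rho_l/\rho(X_i)$. The retained points in $P_l$ form an i.i.d. uniform sequence. Let $I_l$ be their indices up to $N$, and put $m_l=|I_l|$. Almost surely,
$$
m_l/N\to p_l:=\rho_l|P_l|=\rho_l\,s_l^d\det A(x_l)^{-1/2}.
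$$
With $f_{m_l,\delta}$ evaluated at the images of these points under $T_l^{-1}$, we have
$$
\log V_N(U;I_l)\le m_l\Big(f_{m_l,\delta}+2\log s_l+\frac2d\log\frac N{m_l}\Big).
$$
The scale $s_l$ cancels in the limit, and (3.2) gives
$$
\limsup\frac1N\log V_N(U;I_l)\le p_l\Big(\kappa(\delta)+\frac1d\log\det A(x_l)-\frac2d\log\rho_l\Big)\le p_l\big(e_\psi(x_l)+C\eta\big).
$$
Since $\sum p_l\ge1-2\eta$, eventually at most $3\eta N$ indices lie in no $I_l$. By (3.1) and Lemma 3.2,
$$
\limsup\frac1N\log V_N(U\cap\mathcal C_M)\le\int we_\psi\,d\mu+C_M\sqrt\eta ,
$$
where $w=p_l/\mu(P_l)$ on $P_l$ and $w=0$ elsewhere. Here $0\le w\le1$ and $\int w\,d\mu\ge1-2\eta$. So the right side tends to $s_0+S(\psi)$ as $\eta\downarrow0$. ∎

*Proof of Theorem 3.1(i).* Fix an integer $M$ and a rational $a$. By separability, countably many of the neighborhoods in Proposition 3.5 cover $\{\psi\in\mathcal C_M:s_0+S(\psi)<a\}$. Discard the corresponding null sets, for all $M$ and $a$. If $F\subset\mathcal C_M$ is closed and $s_0+\sup_FS<a$, then finitely many of these neighborhoods cover $F$. Since $V_N$ is subadditive in $F$, the bound follows. ∎

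### 3.5. The lower bound

*Proof of Theorem 3.1(ii).* It suffices to treat one pair $(\psi,r)$, because we can then use rational $r$ and a countable subset of $\mathcal C^\infty$ that is dense in the $C^2(K)$ norm. Write $A=A_\psi$ and fix a small $\eta>0$. Constants $C$ may depend on $\psi$ and $\mu$, but not on $\eta$.

*Step 1: localizing a concave function.* Choose a smooth $g$ with $g=1$ on $Q$ and $g=-1$ outside $(1+\eta/2)Q$. Choose $\delta\in(0,1)$ with $2\delta\|D^2g\|_\infty\le\eta$. For $v\in\mathcal F_\delta$ put
$$
w_v=\min\{v-q-2\delta g,\ 0\}.
$$
This function equals $v-q-2\delta$ on $Q$. It vanishes outside $(1+\eta/2)Q$, and we extend it by zero to $\mathbb R^d$. The functions $w_v$ are uniformly Lipschitz. Since a minimum preserves a semiconcavity bound,
$$
D^2w_v\le(1+\eta)\,\mathrm{Id} \tag{3.4}
$$
in the sense of distributions. Fix $m\ge\eta^{-4}$ as in Lemma 3.4.

*Step 2: tiling.* Choose finitely many disjoint cubes $D_l\subset K^\circ$ of total $\mu$-measure at least $1-\eta$. Take them so small that, for some constants $A_l$ and $\rho_l$,
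$$
(1-\eta)A_l\le A\le(1+\eta)A_l,\qquad(1-\eta)\rho_l\le\rho\le(1+\eta)\rho_l\qquad\text{on }D_l .
$$
Define $s_l=s_l(N)$ by
$$
N\rho_l\,s_l^d\det A_l^{-1/2}=(1+3\eta)m. \tag{3.5}
$$
Tile $\mathbb R^d$ by translates of $(1+\eta)s_lA_l^{-1/2}Q$, and keep the $n_l$ tiles contained in $D_l$. Then $mn_l/N$ converges to $(1+O(\eta))\mu(D_l)$. For a tile $P$ with center $x_P$, let $T_Pz=x_P+s_lA_l^{-1/2}z$, and call $T_P(Q)$ its *core*.

Call $P$ *good* if its core contains at least $m$ of the points $X_1,\ldots,X_N$, and the first $m$ of them, mapped to $Q$ by $T_P^{-1}$, satisfy (3.3) for some set $J_P$. We identify $J_P$ with the corresponding set of design indices.

The expected number of points in a core is at least $(1+\eta)m$. By Chebyshev's inequality, there are fewer than $m$ with probability at most $\eta$. Given that there are at least $m$, the law of the first $m$ mapped points tends in total variation to that of $\xi$, uniformly over the tiles. This is because the tiles shrink and $\rho$ is continuous. So for large $N$ each tile is good with probability at least $1-3\eta$.

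Changing one design point affects at most two tiles, and $n_l$ is of order $N$. By the bounded differences inequality and Borel–Cantelli, almost surely at least $(1-4\eta)n_l$ tiles in each $D_l$ are good for large $N$. Let $I$ be the set of indices in no $J_P$. Then $|I|\le C\eta N$.

*Step 3: gluing.* For each good tile choose any $v_P\in\mathcal F_\delta$, and put
$$
W=\sum_{P\text{ good}}s_l^2\,w_{v_P}\circ T_P^{-1},
$$
where $l$ is the index of the cube containing $P$. Each summand is supported in the interior of its tile. By (3.4), $D^2W\le\frac{1+\eta}{1-\eta}A$ on $K^\circ$.

Let $\theta=(1-\eta)^2/(1+\eta)$, and let $\epsilon$ be $\eta$ times the least eigenvalue of $A$ over $K$. Then $D^2(\psi+\theta W)\le-\epsilon\,\mathrm{Id}$. Choose $\tau_i\in[0,r_i^2/2]$ for $i\in I$, and set $\tau_i=0$ otherwise. By Lemma 3.3,
$$
\varphi=\psi+\theta W+\epsilon\chi_\tau=(\psi+\theta W-\epsilon q)+\epsilon(q+\chi_\tau)
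$$
is concave. Both $\sup|\varphi-\psi|$ and $\operatorname{Lip}(\varphi-\psi)$ tend to zero, uniformly in all the choices. So $\varphi\in B(\psi,r)$ for large $N$.

*Step 4: counting.* For $i\in J_P$, the value $\varphi(X_i)$ equals $\theta s_l^2\,v_P(T_P^{-1}X_i)$ plus a term that depends on none of the choices. With the $v_P$ fixed, the values at the indices in $I$ fill a box with sides $\epsilon r_i^2/2$. The data of $B(\psi,r)$ form a convex set, so Fubini's theorem gives
$$
V_N(B(\psi,r))\ge\prod_{P\text{ good}}\Big[\big(\theta s_l^2(N/m)^{2/d}\big)^{|J_P|}\,v_{m,\delta}(\,\cdot\,;J_P)\Big]\ \prod_{i\in I}\frac{\epsilon N^{2/d}r_i^2}2 .
$$
By (3.5), $s_l^2(N/m)^{2/d}=(1+3\eta)^{2/d}\rho_l^{-2/d}\det A_l^{1/d}$. Hence, by (3.3), a good tile in $D_l$ contributes at least
$$
m\Big(\kappa_d+\frac1d\log\det A_l-\frac2d\log\rho_l-C\sqrt\eta\Big)
$$
to the logarithm. By Lemma 3.2, the product over $I$ contributes at least $-C\sqrt\eta\,N$. Summing over the tiles,
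$$
\liminf\frac1N\log V_N(B(\psi,r))\ge\int e_\psi\,d\mu-C\sqrt\eta .
$$
Let $\eta\downarrow0$ along a sequence. ∎

*Proof of upper semicontinuity.* Let $\psi\in\mathcal C_M$ and $a>s_0+S(\psi)$. Take $U$ from Proposition 3.5, with $3M$ in place of $M$. Let $\psi'\in U\cap\mathcal C_M$ have finite entropy. For $t$ near $1$ and $h$ small, a small ball $B(\psi'_{t,h},r)$ lies in $U\cap\mathcal C_{3M}$. Part (ii) gives $s_0+S(\psi'_{t,h})\le a$, and Lemma 2.1(iii) then gives $s_0+S(\psi')\le a$. ∎

## 4. Large deviations and the limit shape

### 4.1. Main results

We set $S-G=-\infty$ wherever $G=\infty$.

**Theorem 4.1.** *For almost every design, the following holds for every energy $G$ satisfying Assumption 2.2. The maximum of $S-G$ is finite and attained, and*
$$
\lim_{N\to\infty}\frac1N\log\big(N^{2N/d}Z_N\big)=s_0+\max(S-G).
$$
*Under $\Pi_N$, the functions $\Psi_N$ satisfy the large deviation principle in $\mathcal C$ with speed $N$ and good rate function*
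$$
\mathcal I=G-S+\max(S-G).
$$

**Theorem 4.2.** *Under Assumption 2.2, the Hessian of every maximizer of $S-G$ is absolutely continuous on $K^\circ$, and any two maximizers differ by an affine function.*

Suppose the energy fixes the affine part, so that the maximizer $\psi^*$ is unique. Then for each $\epsilon>0$ the probability $\Pi_N(\operatorname{dist}(\Psi_N,\psi^*)\ge\epsilon)$ decays exponentially in $N$. We call $\psi^*$ the *limit shape*.

**Example 4.3.** In Section 2.3, a nonnegative $f\in\mathcal C^\infty$ satisfies $\int x(1-x)(-f'')\,dx\le G(f)$. Since $\log u\le u-1$, this gives
$$
S(f)-G(f)\le-1-\int_0^1\log(x(1-x))\,dx=1 .
$$
The function $H(x,1-x)$ attains this value. By Lemma 4.4 below, it is a maximizer. Comparing with (2.2), we find $\kappa_1=1-\gamma$.

### 4.2. Proof of Theorem 4.1

**Lemma 4.4.** *Let $G(\psi)$ and $S(\psi)$ be finite, let $O$ be a neighborhood of $\psi$, and let $\eta>0$. There are $\varphi\in\mathcal C^\infty\cap O$ and $r>0$ such that $S(\varphi)\ge S(\psi)-\eta$ and $G\le G(\psi)+\eta$ on $B(\varphi,r)$.*

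*Proof.* Take $\varphi=(1-\epsilon)\psi_{t,h}+\epsilon c$. Choose first $t$ near $1$, then $\epsilon$ small, and then $h$ and $r$ small. Lemma 2.1 gives $\varphi\in O$ and the bound on $S(\varphi)$.

Let $\varphi'\in B(\varphi,r)$. Its gradient lies within $Ch+r$ of $(1-\epsilon)\Gamma$. It therefore lies in $\Gamma$, because $0$ is an interior point of $\Gamma$. Also $\sup|\varphi'-(1-\epsilon)\psi_t-\epsilon c|\le r_0\epsilon$. Now apply (c) and (d). ∎

*Proof of Theorem 4.1.* By (b) and Lemma 2.1(ii), each sublevel set of $G-S$ lies in some $\mathcal C_M$. There $G-S$ is lower semicontinuous, so its sublevel sets are compact. By (c) with $\epsilon=1$, it is finite at $c+hq$ for small $h>0$. Hence the maximum is finite and attained.

For $E\subset\mathcal C$ let
$$
\Lambda_N(E)=N^{2N/d}\int_{\{\Psi_N\in E\}}e^{-NG_N(y)}\,dy .
$$
It suffices to compare the exponential rate of $\Lambda_N(E)$ with $s_0+\sup_E(S-G)$, from below for open $E$ and from above for closed $E$.

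Let $E$ be open, and let $\psi\in E$ with $S(\psi)-G(\psi)$ finite. Take $\varphi\in E$ and $r$ from Lemma 4.4, with $r$ small. By Lemma 2.1(iv), for large $N$ all data of functions in $B(\varphi,r)$ give $\Psi_N\in E$. Theorem 3.1(ii) yields
$$
\liminf\frac1N\log\Lambda_N(E)\ge s_0+S(\psi)-G(\psi)-2\eta .
$$

Let $E$ be closed. By Lemma 3.2, $V_N(\mathcal C_M)=M^NV_N(\mathcal C_1)\le(CM)^N$ for large $N$. By (b), for a large integer $R$ the region $\{G_N\ge R\}$ contributes at most $\sum_{k\ge R}(Cke^{-k})^N$. The exponential rate of this sum tends to $-\infty$ as $R\to\infty$.

Split the region $\{G_N<R\}$ into finitely many layers $\{j\eta\le G_N<(j+1)\eta\}$. Let $E^\eta$ be the closed $\eta$-neighborhood of $E$. Suppose $y$ lies in the $j$th layer and $\Psi_N\in E$. By Lemma 2.1(iv), for large $N$ the vector $y$ is the data of a function in the compact set $E^\eta\cap\{G\le(j+1)\eta\}$. By Theorem 3.1(i), each layer has rate at most $s_0+\sup_{E^\eta}(S-G)+\eta$. Let $R\to\infty$ and then $\eta\downarrow0$, using the compactness of the sublevel sets of $G-S$. ∎

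### 4.3. Proof of Theorem 4.2

The entropy does not see singular curvature, so strict concavity of $\log\det$ is not enough. We show that smoothing at scale $h$ costs $O(h)$, and gains more than any multiple of $h$ if singular curvature is present.

Let $\psi$ be a maximizer and put $A=A_\psi$. Let $R$ be the singular part of $-D^2\psi$, and let $\nu=\operatorname{tr}R$. Fix an open ball $B$ whose concentric triple $3B$ has closure in $K^\circ$. We prove that $\nu(B)=0$.

*Step 1: a local smoothing.* Choose $b\in C_c^\infty(3B)$ with $0\le b\le1$ and $b=1$ on $2B$. For $|z|\le1$ and small $h$, the map $F_z(x)=x+hb(x)z$ is a diffeomorphism of $K^\circ$ with $DF_z=\mathrm{Id}+O(h)$. Let $\zeta$ be uniform on the unit ball, and put
$$
\psi^h=\mathbb E[\psi\circ F_\zeta],\qquad A_h=\mathbb E\big[DF_\zeta^{\mathsf T}(A\circ F_\zeta)DF_\zeta\big].
$$
The function $\psi$ is Lipschitz on $3B$. Hence $|\psi^h-\psi|\le Ch$, and $\nabla\psi^h$ lies within $Ch$ of $\Gamma$.

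On $B$, the function $\psi^h$ is the average of $\psi$ over balls of radius $h$. Let $R_h$ denote the corresponding average of $R$. The chain rule holds for distributions by mollification, and gives
$$
-D^2\psi^h\ge A_h+\mathbf 1_BR_h-C_1h\,\mathrm{Id}.
$$
Put $\varphi=(1-\epsilon)(\psi^h+C_1hq)+\epsilon c$, with $\epsilon=C_2h$. Then $\varphi$ is concave and $A_\varphi\ge(1-\epsilon)(A_h+\mathbf 1_BR_h)$. If $C_2$ is large enough, then $\nabla\varphi\in\Gamma$ and (c) applies. Thus $G(\varphi)\le G(\psi)+Ch$, and maximality gives
$$
S(\varphi)\le S(\psi)+Ch. \tag{4.1}
$$

*Step 2: the gain in entropy.* The image of $\mu$ under $F_z$ has density $\rho\,(1+O(h))$, and $\log\det A$ is integrable. By Jensen's inequality,
$$
\int\log\det A_h\,d\mu\ge\int\log\det A\,d\mu-Ch .
$$
On $B$ put $\nu_h=\operatorname{tr}R_h$ and $a_h=\operatorname{tr}A_h$. Then $\det(A_h+R_h)\ge(1+\nu_h/a_h)\det A_h$. So (4.1) implies
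$$
\int_B\log(1+\nu_h/a_h)\,dx\le Ch .
$$
Because $\psi$ is locally Lipschitz, a ball of radius $h$ centered in $B$ has $(-\Delta\psi)$-measure at most $Ch^{d-1}$. Therefore $\nu_h\le C/h$, and
$$
\int_B\nu_h\log(1+\nu_h/a_h)\,dx\le C. \tag{4.2}
$$

*Step 3: conclusion.* For $u,s\ge0$ we have $us\le s\log(1+s)+e^u-1$. Apply this with $s=\nu_h/a_h$ and a nonnegative $u\in C_c(B)$, multiply by $a_h$, and use (4.2). Letting $h\downarrow0$ gives
$$
\int u\,d\nu\le C+\int(e^u-1)\operatorname{tr}A\,dx .
$$
Let $u$ decrease to $T\mathbf 1_E$, where $E\subset B$ is a compact Lebesgue null set. Then $T\nu(E)\le C$ for every $T>0$. Since $\nu$ is singular, $\nu(B)=0$. Hence $R=0$.

Finally, let $\psi$ and $\psi'$ be two maximizers. Comparing with their midpoint and using strict concavity of $\log\det$, we get $A_\psi=A_{\psi'}$ a.e. Neither Hessian has a singular part, so $D^2(\psi-\psi')=0$. ∎

## 5. Explicit limits

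### 5.1. The Shannon entropy

Let $K$ be the unit simplex in $\mathbb R^n$, of dimension $d=n-1$. We use $p_1,\ldots,p_d$ as coordinates and take the barycenter $\bar e$ as the origin for dilations. Let $\mu$ and $\mu_\partial$ be the uniform probability measures on $K$ and on its boundary. For $\psi$ continuous on $K$, the *Jensen gap* is
$$
\operatorname{Gap}(\psi)=\int\psi\,d\mu-\int\psi\,d\mu_\partial .
$$
For general $\psi\in\mathcal C$, set $\operatorname{Gap}(\psi)=\lim_{t\uparrow1}\operatorname{Gap}(\psi_t)$; we check below that this limit is increasing.

The gap vanishes on affine functions. To fix the affine part, let $z_j$ be the midpoint of $\bar e$ and the $j$th vertex, and put
$$
G(\psi)=n\operatorname{Gap}(\psi)+\max_j|\psi(z_j)| .
$$

**Theorem 5.1.** *This energy satisfies Assumption 2.2, and its limit shape is $H-H(z_1)$. For $f\in\mathcal C^\infty$,*
$$
\mathcal I(f)=\frac1d\int\big(\operatorname{tr}\Sigma-\log\det\Sigma-d\big)\,d\mu+\max_j|f(z_j)|,\qquad\Sigma=(D^2H)^{-1}D^2f .
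$$
*The same limit shape arises if the data are chosen uniformly from the convex set $\{G_N\le1\}$.*

The integrand is, up to a constant factor, the rate function of a normalized Wishart matrix.

*Proof.* Write $\psi=\ell-u$, where $\ell$ is a supporting affine function at the origin. Then $u$ is convex, $u\ge0$ and $u(0)=0$. The measure $\mu$ is the law of $Tx$, where $x\sim\mu_\partial$ and $T$ is independent with density $d\,s^{d-1}$ on $[0,1]$. Thus
$$
\operatorname{Gap}(\psi_t)=\mathbb E[u(tx)-u(tTx)],
$$
which is nondecreasing in $t$ by convexity. So $\operatorname{Gap}$ is a supremum of continuous linear functionals, and (a), (c) and (d) follow.

Since $u(tTx)\le Tu(tx)$ and $\mathbb ET=d/n$, we get $\int u\,d\mu\le n\operatorname{Gap}(\psi)$. By Lemma 2.1(i) this bounds the values $u(z_j)$. Hence $\sup|\ell|\le CG(\psi)$, and (b) follows.

The matrix $U=(-D^2H)^{-1}$ has entries $p_i\delta_{ij}-p_ip_j$. It annihilates the normal vector on each facet, and $\sum_j\partial_jU_{ij}=1-np_i$. Two integrations by parts give, for smooth $f$,
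$$
n\operatorname{Gap}(f)=\frac1d\int\operatorname{tr}\big(U(-D^2f)\big)\,d\mu. \tag{5.1}
$$
This is the case of the simplex in Donaldson's identity [13, Lemma 3.3.5].

The mean of $H$ over the simplex is $\sum_{k=2}^n1/k$, and each facet is a simplex with $n-1$ vertices. So $n\operatorname{Gap}(H)=1$. By (5.1), for $f\in\mathcal C^\infty$ the difference
$$
(G-S)(f)-(G-S)(H-H(z_1))
$$
equals the expression claimed for $\mathcal I(f)$, and this expression is nonnegative. By Lemma 4.4, $H-H(z_1)$ is a maximizer of $S-G$. Every maximizer vanishes at the points $z_j$, since $S$ and $\operatorname{Gap}$ are unchanged by adding an affine function. So Theorem 4.2 gives uniqueness.

Finally, $G_N$ is positively homogeneous. Hence $Y\sim\Pi_N$ can be written as $RY'$, where $Y'$ is uniform on $\{G_N\le1\}$ and $NR$ is an independent gamma variable with shape $N+1$. Since $R\to1$, the last assertion follows. ∎

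**Corollary 5.2.** *In this model, for almost every design and every $\xi\in\mathbb R^n$,*
$$
\min_{i\le N}\big(\langle\xi,X_i\rangle-Y_i\big)\to-\log\sum_{k=1}^ne^{-\xi_k}+H(z_1)
$$
*in $\Pi_N$-probability.*

*Proof.* The convex functions $\langle\xi,\cdot\rangle-\Psi_N$ converge locally uniformly in probability to $\langle\xi,\cdot\rangle-H+H(z_1)$. This limit has a unique minimizer, which is interior, and its minimum is the right side. Convexity and the density of the design give the claim. ∎

Concavity of the data says exactly that each of these $N$ hyperplanes attains the minimum somewhere. The limit is the softmin of [7], up to an additive constant.

### 5.2. The Brenier map and the Boltzmann entropy

Return to general $K$ and $\mu$. Let $\Gamma$ be a convex body with $0$ in its interior, and let $\lambda$ be the uniform probability measure on $\Gamma$. Let $G(\psi)=0$ if $\nabla\psi\in\Gamma$ a.e. and $|\psi(0)|\le1$, and let $G(\psi)=\infty$ otherwise. Assumption 2.2 holds, and $\Pi_N$ is the uniform distribution on the data of these functions.

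**Theorem 5.3.** *For almost every design, the random measures $(\nabla\Psi_N)_\#\mu$ satisfy the large deviation principle in the weak topology, with speed $N$ and rate function*
$$
\nu\mapsto\frac1d\operatorname{Ent}(\nu\,|\,\lambda),
$$
*where $\operatorname{Ent}$ is the relative entropy. The map $-\nabla\Psi_N$ converges in $\mu$-measure, in probability, to the Brenier map from $\mu$ to the uniform distribution on $-\Gamma$. Moreover,*
$$
N^{2/d}Z_N^{1/N}\to e^{\kappa_d}\,|\Gamma|^{1/d}\exp\Big(-\frac1d\int\log\rho\,d\mu\Big).
$$

*Proof.* Let $G(\psi)=0$ and $\nu=(\nabla\psi)_\#\mu$. We use the Jacobian formula for gradients of convex functions ([20, Theorem 4.4] and [2, Lemma 5.5.3]). It says that $\nu$ is absolutely continuous if and only if $\det A_\psi>0$ a.e., and that its density at $\nabla\psi(x)$ is then $\rho(x)/\det A_\psi(x)$. Therefore
$$
\operatorname{Ent}(\nu\,|\,\lambda)=\log|\Gamma|+\int\log\rho\,d\mu-d\,S(\psi),
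$$
with both sides infinite in the singular case.

By Brenier's theorem [9], every probability measure on $\Gamma$ equals $(\nabla\psi)_\#\mu$ for some $\psi$ with $G(\psi)=0$, and $\nabla\psi$ is unique a.e. This gives the maximum of $S-G$, and shows that $\mathcal I(\psi)=\frac1d\operatorname{Ent}(\nu\,|\,\lambda)$. Convergence in $\mathcal C$ implies convergence of gradients almost everywhere. The assertions now follow from Theorem 4.1 and the contraction principle. ∎

### 5.3. Bounded concave functions and the flat prior

Let $\mathcal B=\{\psi\in\mathcal C:0\le\psi\le1\}$. Let $G=0$ on $\mathcal B$ and $G=\infty$ elsewhere. Assumption 2.2 holds with $c=r_0=\frac12$. Now $Z_N$ is the probability, given the design, that $N$ independent uniform heights in $[0,1]$ lie on the graph of a function in $\mathcal B$.

**Corollary 5.4.** *The entropy has a unique maximizer $\psi^*$ on $\mathcal B$. For almost every design, $\psi^*$ is the limit shape and $N^{2/d}Z_N^{1/N}\to e^{s_0+S(\psi^*)}$.*

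*Proof.* Only uniqueness needs proof. Suppose two maximizers differ by an affine function $\ell\ne0$. Their midpoint $\psi$ is a maximizer with $|\ell|/2\le\psi\le1-|\ell|/2$. If $\ell$ is constant, then $(1+\epsilon)\psi$ lies in $\mathcal B$ for small $\epsilon>0$ and has larger entropy. Otherwise the same is true of $\psi-\epsilon\ell^2$. Both cases contradict maximality. ∎

Now suppose we observe $f(X_i)+\varepsilon_i$ for $i\le N$, where $f\in\mathcal B$ and the errors are independent $N(0,\sigma^2)$ variables, independent of the design. Take the uniform measure $\Pi_N$ as the prior for the vector of values. This is the Bayesian counterpart of concave least squares.

**Theorem 5.5.** *Almost surely, the posterior law of $\Psi_N$ concentrates exponentially fast at the unique maximizer $\psi_f$ over $\mathcal B$ of*
$$
S(\psi)-\frac1{2\sigma^2}\int(\psi-f)^2\,d\mu .
$$
*If $0<\inf f\le\sup f<1$, then $\psi_f\ne f$, so the posterior is inconsistent.*

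*Proof.* Let $G^f(\psi)=\frac1{2\sigma^2}\int(\psi-f)^2d\mu$ on $\mathcal B$, and $G^f=\infty$ elsewhere. This energy satisfies Assumption 2.2. It is strictly convex on $\mathcal B$, so $S-G^f$ has a unique maximizer.

The class $\mathcal B$ is uniformly bounded, and it is totally bounded in the uniform norm on every compact subset of $K^\circ$. So the strong law holds uniformly over $\psi\in\mathcal B$:
$$
\frac1N\sum_{i\le N}\big(\psi(X_i)-f(X_i)-\varepsilon_i\big)^2\to\int(\psi-f)^2d\mu+\sigma^2 .
$$
Hence the posterior density is within a factor $e^{o(N)}$ of the Gibbs density for $G^f$, uniformly on their common support. Theorem 4.1 gives the concentration.

If $S(f)=-\infty$, then clearly $\psi_f\ne f$. Otherwise replace $f$ by $f+\epsilon(f-\frac12)$, which lies in $\mathcal B$ for small $\epsilon>0$. This raises $S$ by $\log(1+\epsilon)$ and raises $G^f$ by only $O(\epsilon^2)$. So $f$ is not the maximizer. ∎

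The flat prior therefore acts as a log-determinant penalty on the Hessian. Carlier and Radice [11] introduced such a penalty by hand, to approximate variational problems with a convexity constraint. Here it comes from volume alone.

## Appendix: Proof of Lemma 2.1

(i) For $x\in K_j$, the set $K^\circ$ contains a ball around $x$ of radius $s=c_K2^{-j}$, where $c_K>0$. By concavity, $\psi(x)$ is at least the average of $\psi$ over this ball. Also $\psi(x)\le2\psi(z)-\psi(2z-x)$, and we average this over $|z-x|\le s/2$. Thus $|\psi|\le CM2^{dj}$ on $K_j$. The same bound on $K_{j+1}$ gives the Lipschitz bound on $K_j$. Compactness follows from the Arzelà–Ascoli theorem and Fatou's lemma.

(ii) Let $\psi\in\mathcal C_1$. By (i) and the divergence theorem, $\int_{K_j}\operatorname{tr}A_\psi\,dx\le C2^{(d+1)j}$. The shell $K_j\setminus K_{j-1}$, with $K_0=\emptyset$, has volume of order $2^{-j}$. By Jensen's inequality, the integral of $\log(1+\operatorname{tr}A_\psi)$ over this shell is at most $Cj2^{-j}$. Since $\det A\le(\operatorname{tr}A)^d$, the positive part of $\log\det A_\psi$ has integral at most $C$. Concavity and the scaling identity are immediate, and scaling extends the bound to all integrable $\psi$.

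(iii) The function $\log\det A_\psi$ is integrable, and
$$
S(\psi_t)=2\log t+\frac{t^{-d}}d\int_{tK}\log\det A_\psi(x)\,\rho(x/t)\,dx .
$$
This tends to $S(\psi)$ by dominated convergence. For $t<1$, the function $\psi_t$ is concave in a neighborhood of $K$, which gives the smoothness and the uniform convergence of $\psi_{t,h}$. Moreover $A_{\psi_{t,h}}\ge A_{\psi_t}*k_h$. By Jensen's inequality,
$$
\log\det A_{\psi_{t,h}}\ge(\log\det A_{\psi_t})*k_h ,
$$
and the right side converges in $L^1(K)$ to $\log\det A_{\psi_t}$.

(iv) Almost surely the design is dense in $K$. Suppose $\varphi_N\in\mathcal C_M$ and $\varphi_N'\in\mathcal C$ agree at $X_1,\ldots,X_N$. Every subsequence has a further subsequence along which $\varphi_N$ converges to some $\varphi$. Along it, $\varphi_N'(X_i)\to\varphi(X_i)$ for every $i$. Concave functions that converge on a dense set converge locally uniformly [25, Theorem 10.8]. So $\operatorname{dist}(\varphi_N,\varphi_N')\to0$. ∎
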